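\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\kk}{\overline{\mathbb{F}}_q}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gs}{\mathfrak{s}}
\newcommand{\al}{\alpha}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{On the Correlations of the Fractional Parts of $\al x^d$\\ over Function Fields}
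\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the fractional parts of $\al x^d$, $x\in\fq[t]$, on the scale of their mean spacing. For any $d,k\ge2$ we prove that over a fixed finite field of large enough characteristic their $k$-level correlation is Poissonian for almost every $\al$. This is the function field form of a conjecture of Rudnick, Sarnak and Zaharescu.
\end{abstract}

\section{Introduction and statement of main results}

Let $\fq$ be a finite field of characteristic $p$. A Laurent series $\beta=\sum_i\beta_it^{-i}\in\fq((1/t))$ is the sum of its polynomial part $[\beta]$ and its fractional part $\{\beta\}=\sum_{i\ge1}\beta_it^{-i}$. We call $\beta_1,\beta_2,\dots$ the digits of $\beta$. The fractional parts form a compact group $\T$, and we normalise Haar measure to give $\T$ measure $1$.

Fix $d\ge2$ and $\al\in\T$, and consider the points $\{\al x^d\}$ with $x\in\fq[t]$, $\deg x<n$. A test function is a locally constant, compactly supported function $\phi$ on $\fq((1/t))^{k-1}$. The $k$-level correlation of our points is
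$$R_k(\phi;\al,n)=q^{-n}\sum_{x_1,\dots,x_k}\phi\left(t^n\{\al(x_2^d-x_1^d)\},\dots,t^n\{\al(x_k^d-x_1^d)\}\right),$$
where the sum is over polynomials of degree less than $n$ whose $d$-th powers are nonzero and distinct. If the points belonging to distinct $d$-th powers were independent and uniform in $\T$, the expectation of $R_k$ would tend to $\int\phi$. The $k$-level correlation is called Poissonian if $R_k(\phi;\al,n)\to\int\phi$ for all test functions.

Over the integers it is conjectured that all correlations are Poissonian for almost all $\al$, see \cite{rs,rsz}. The case $k=2$ is a theorem of Rudnick and Sarnak. Our main result covers every order and every degree over $\fq[t]$, with $q$ fixed and $n\to\infty$.

\begin{thm}\label{thm1}
For $d,k\ge2$ there are $q_0$ and $\delta>0$, depending only on $d$ and $k$, with the following property. Assume $p>2dk$ and $q\ge q_0$, and let $\phi$ be a test function. Then
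$$R_k(\phi;\al,n)=\int\phi+O\left(q^{-\delta n}\right)$$
for all $\al\in\T$ outside a set of measure $O(q^{-\delta n})$. The implied constants do not depend on $\al$ or $n$.
\end{thm}

\begin{thm}\label{thm2}
Under the same assumptions on $p$ and $q$, the $k$-level correlation of $\{\al x^d\}$ is Poissonian for almost every $\al\in\T$.
\end{thm}

The correlations control the number of points in a small ball. Let $Z_{\al,n}$ be the number of nonzero $d$-th powers $x^d$, $\deg x<n$, with $\{\al x^d\}\in\beta+t^{-n}\T$, where $\beta\in\T$ is uniformly random. Put $\lambda=1/\gcd(d,q-1)$.

\begin{thm}\label{thm3}
Let $\varepsilon>0$. If $p$ is large enough in terms of $d$ and $\varepsilon$, then for almost every $\al\in\T$
$$\limsup_{n\to\infty}\sum_{j\ge0}\left|\Pr(Z_{\al,n}=j)-\frac{\lambda^j}{j!}\exp(-\lambda)\right|\le\varepsilon.$$
\end{thm}

The condition on the field depends on $k$. We therefore do not obtain all correlations at once over a single field, which is why $\varepsilon$ appears in Theorem \ref{thm3}. We also prove nothing about a specified $\al$, or about the integers.

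The idea of the proof is to compare a typical $\al$ with $\al=1/r$, where $r$ is a prime of degree slightly larger than $n$. For $1/r$ the correlation can be computed with additive characters. In general $q^nR_k$ counts the points of a variety depending on $\al$, and we show that its cohomology in high degrees stays the same as $\al$ moves. The difficulty lies at the boundary, where several of the $x_i$ collide. We handle it by viewing the $x_i$ as sections of a family of planes over $\PP^1$, and moving them by area-preserving maps.

Section \ref{related} discusses earlier work, and section \ref{back} collects the tools and defines the varieties. Section \ref{prime} treats $\al=1/r$. Section \ref{deform} gives a condition under which the family of varieties is locally trivial, and section \ref{rational} shows that this condition rarely fails when $\al$ has denominator $r$. The theorems are proved in section \ref{main}.

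\section{Related work}\label{related}

\subsection{The integers}

The numbers $\al n^2\bmod 1$ describe the spectrum of the boxed oscillator, a basic test of the prediction of Berry and Tabor \cite{bt} that generic integrable systems have Poisson level statistics. Rudnick and Sarnak \cite{rs} proved that the pair correlation of $\al n^d\bmod1$ is Poissonian for almost all $\al$. Other proofs for $d=2$ are in \cite{ms,hb}.

Rudnick, Sarnak and Zaharescu \cite{rsz} conjectured that all correlations of $\al n^2$ are Poissonian under Diophantine conditions which almost every $\al$ satisfies. They proved this along a subsequence for $\al$ that are extremely well approximable by fractions with prime denominators. Such $\al$ form a null set. Higher degrees are studied in the same spirit in \cite{fkz}. Section \ref{prime} below is the argument of \cite{rsz} transferred to $\fq[t]$.

For almost all $\al$, Technau and Walker \cite{tw} evaluated the triple correlation of $\al n^2$, $n\le N$, in windows containing at least $N^{1/4+\varepsilon}$ points on average. See also \cite{lrt} for recent work on the correlations of $\al n^d$. For $d=2$ and $k\ge3$ we know of no published proof of Poissonian correlation on the scale of the mean spacing for almost all $\al$, over the integers or over $\fq[t]$.

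\subsection{Fixed finite fields}

We bound the support of vanishing cycles and combine this with Katz's exponential bound for Betti numbers. This way of obtaining power savings over a fixed large field is that of Sawin \cite{sawin} and of Sawin and Shusterman \cite{ss}, and it builds on Katz's appendix to \cite{hooley}.

\subsection{Stability}

Lemma \ref{lift} is an argument of the type ``infinitesimal stability implies stability'', familiar from Mather's theory and from its Lagrangian version with generating functions \cite{agv}. Critical points of a potential are described as rational curves in a glued threefold in \cite{ferrari}. In our setting the trivialisation is allowed to depend on the $k$-tuple. As a result only jets of order less than $2k$ matter, however degenerate the singularity is.

\section{Background}\label{back}

\subsection{Notation and conventions}

Throughout, $d,k\ge2$ and $p>2dk$, and $n$ is large in terms of all the other data. The letter $C$ denotes constants depending only on $d$ and $k$. Constants in the $O$-notation may also depend on $q$ and $\phi$. Varieties are over $\kk$, and $\Omega$ is an algebraically closed extension of $\kk$. To bound the dimension of a constructible set we bound the transcendence degree over $\kk$ of its $\Omega$-points. We fix a prime $\ell\neq p$ and write $\mu_d$ for the group of $d$-th roots of unity in $\kk$.

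The degree of a closed subset $B$ of an affine space is the sum of the degrees of its irreducible components. It is submultiplicative under intersection, and does not increase on passing to the closure of a linear image \cite{heintz}. Slicing by coordinate hyperplanes shows that $B$ has at most $q^{\dim B}\deg B$ points with coordinates in $\fq$.

\subsection{\'Etale cohomology}\label{etale}

We use the Grothendieck--Lefschetz trace formula and the following results.

\begin{itemize}
\item (Deligne \cite{deligne}) For a variety over $\fq$, the Frobenius eigenvalues on $H^i_c(\cdot,\Ql)$ have absolute value at most $q^{i/2}$.
\item (Katz \cite[Theorem 12]{katz}) For a subscheme of $\A^N$ defined by $N'$ equations of degree at most $d$, we have $\sum_i\dim H^i_c\le3(d+2)^{N+N'}$.
\item (Purity, \cite{sga1}) The complement of a closed set of codimension at least $2$ in $\PP^N$ is simply connected. The complement of such a set in $\A^N$ has no nontrivial connected Galois \'etale cover of degree prime to $p$.
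\end{itemize}

\begin{lem}\label{lisse}
Let $\pi$ be a proper morphism of varieties and $\cF$ a constructible $\Ql$-sheaf on its source. Suppose that the support of $\cF$ has fibres of dimension at most $D$, and that $\cF$ is universally locally acyclic outside a closed set with fibres of dimension at most $D'\le D$. Then $R^i\pi_*\cF$ is lisse for $i\ge D+D'+2$.
\end{lem}

\begin{proof}
Pull back to the spectrum of a strictly henselian discrete valuation ring. Nearby cycles are right exact for the perverse $t$-structure \cite[\S4.4]{bbd}. So the sheaf of vanishing cycles $R^j\Phi\cF$ has support of dimension at most $\min(D',D-j)$. Its cohomology vanishes above degree $D'+D-j$, and hence that of $R\Phi\cF$ vanishes above degree $D+D'$. For $i\ge D+D'+2$ every specialisation map of $R^i\pi_*\cF$ is therefore bijective.
\end{proof}

\subsection{The correlation varieties}\label{varieties}

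Every test function is a finite linear combination of indicator functions of boxes $\prod_{i=2}^k(\gamma_i+t^{-s}\T)$ with $s\ge0$ and $\gamma_i\in t^s\T$. Let $\phi$ be one such function, so that $\int\phi=q^{-(k-1)s}$. Put
$$m=n-s,\qquad M=(d+1)n+s.$$
Let $V$ be the affine space of polynomials of degree less than $n$, and $A$ the affine space of series $\sum_{i=1}^M\al_it^{-i}$. For $x=(x_1,\dots,x_k)\in V^k$ let $\kappa(\al,x)$ list the first $n+s$ digits of each of the series $\al(x_i^d-x_1^d)$, $2\le i\le k$. It depends only on the first $M$ digits of $\al$, and we identify $\al$ with its truncation in $A$. Let $\kappa_0$ list the same digits of the series $t^{-n}\gamma_i$. Define
\begin{align*}
\cD&=\{(\al,x)\in A\times V^k:\ \kappa(\al,x)=\kappa_0,\ \text{the $x_i^d$ are nonzero and distinct}\},\\
\cW&=\{(\al,x)\in A\times V^k:\ \deg\{\al(x_i^d-x_1^d)\}<-m\ \text{for all $i$}\}.
\end{align*}
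Then $\cD\subset\cW$, and $\cW$ is a closed subscheme, stable under scaling $\al$ or $x$. Denoting fibres over $A$ by subscripts, we have
\begin{equation}\label{count}
q^nR_k(\phi;\al,n)=\#\cD_\al(\fq).
\end{equation}

Choose an integer $e$ with $q^{n+e}\equiv q\pmod d$, and integers $c,b$, so that
$$e=\frac{n}{100dk^3}+O(1),\qquad c=\left\lfloor\frac{e}{6k^2}\right\rfloor,\qquad b=\left\lfloor\frac{c}{4k+8}\right\rfloor.$$
Fix a monic irreducible $r\in\fq[t]$ of degree $n+e$.

\section{A prime denominator}\label{prime}

For distinct elements $h_1,\dots,h_l$ of a field of characteristic $p$, the equations
\begin{equation}\label{curve}
z_1^d-h_1=z_2^d-h_2=\dots=z_l^d-h_l
\end{equation}
define a smooth affine curve. By Kummer theory it is geometrically irreducible, and it is a $\mu_d^l$-cover of the line whose coordinate $W$ is the common value in (\ref{curve}). Each $z_i$ has only simple poles. The functions
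\begin{equation}\label{indep}
1\quad\text{and}\quad z_i^{1-d\nu}\qquad(1\le i\le l,\ \nu\ge0)
\end{equation}
are linearly independent, since different $i$ give different nontrivial characters of $\mu_d^l$. In particular the differentials $\dd z_i=d^{-1}z_i^{1-d}\dd W$ are linearly independent over the constants.

\begin{prop}\label{special}
We have $\#\cD_{1/r}(\fq)=q^{n-(k-1)s}+O(q^{n-e})$.
\end{prop}

\begin{proof}
Put $Q=q^{n+e}$ and view $V(\fq)$ as an additive subgroup of index $q^e$ in $\F_Q=\fq[t]/r$. Let $h_i$ be the remainder of $x_i^d-x_1^d$ modulo $r$, so that $h_1=0$. The condition $\kappa=\kappa_0$ prescribes the first $n+s$ digits of $h_i/r$, and leaves $q^{e-s}$ choices for each of $h_2,\dots,h_k$. By the choice of $e$, every $d$-th root of unity of $\F_Q$ lies in $\fq$. Hence the $x_i^d$ are distinct if and only if the $h_i$ are. The number of admissible $h$ is thus $q^{(k-1)(e-s)}(1+O(q^{-e}))$.

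For each of them we count the points of the curve (\ref{curve}) over $\F_Q$ that lie in $V(\fq)^k$, using additive characters. The trivial character contributes $q^{-ke}(Q+O(Q^{1/2}))$. A nonzero linear form in the $z_i$ is a nonconstant function with simple poles, so by Weil's bound its character sum is $O(Q^{1/2})$. The count is therefore $q^{-ke}Q+O(Q^{1/2})$, and only $O(1)$ of these points have a zero coordinate. Summing over $h$ gives the result.
\end{proof}

\section{Deforming a configuration}\label{deform}

\subsection{Regular points}

Let $(\al,x)\in\cW(\Omega)$ and $L=\Omega((1/t))$. Put
$$w=\al x_1^d,\qquad u_i=-[\al x_i^d-w],\qquad y_i=\{\al x_i^d-w\}.$$
In the polynomial ring $\cP=L[X,U]$ define
$$Y=U+\al X^d-w,\qquad X'=t^{1-n}X,\qquad Y'=t^{m+1}Y,$$
and consider the subrings
$$\cP_+=\Omega[t][X,U],\qquad\cP_-=\Omega[[1/t]][X',Y'].$$
They are the two charts of a family of planes over $\PP^1$. At the point $P_i=(x_i,u_i)$ we have $Y=y_i$. So evaluation at $P_i$ maps $\cP_+$ to $\Omega[t]$ and $\cP_-$ to $\Omega[[1/t]]$, which means that $P_i$ is a section of the family. Let $I_i\subset\cP$ be the ideal of $P_i$, and let $J=I_1^2\cdots I_k^2$. The points $P_i$ need not be distinct.

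We call $(\al,x)$ \emph{regular} if
\begin{equation}\label{reg}
\cP=\cP_++t^{-s-2}\cP_-+L+LX+J.
\end{equation}
The digits of $\al$ beyond the $M$-th affect neither the $P_i$ nor $\cP_-$. Scaling $\al$ or $x$ by a nonzero constant only rescales $X$ and $U$. Neither operation affects regularity.

\begin{lem}\label{dual}
The point $(\al,x)$ fails to be regular if and only if there is a nonzero $L$-linear map $\Lambda:\cP\to L$ with
\begin{equation}\label{lambda}
\Lambda(J)=0,\quad\Lambda(1)=\Lambda(X)=0,\quad\Lambda(\cP_+)\subset\Omega[t],\quad\Lambda(\cP_-)\subset t^s\Omega[[1/t]].
\end{equation}
The points which are not regular form a closed subset of $\cW$ of degree at most $C^n$.
\end{lem}

\begin{proof}
The $L$-space $\cP/(L+LX+J)$ has finite dimension and is spanned by the image of $\cP_-$. An $\Omega$-linear form on it that kills $t^{-s-2}\cP_-$ is therefore continuous. So it is the first digit of a unique $L$-linear form $\Lambda$. It kills $\cP_+$ and $t^{-s-2}\cP_-$ exactly when the last two conditions in (\ref{lambda}) hold. This proves the first assertion.

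For $i+j=2k$, the ideal $J$ contains a product of linear factors with leading form $X^iU^j$. Hence $\cP/J$ is generated by the monomials of degree less than $2k$. This already holds over the polynomial ring $\mathbb{Z}[x_1,u_1,\dots,x_k,u_k]$, where we may fix a finite presentation of the quotient on these generators. The same generation statement holds in the coordinates $X',Y'$ over $\Omega[[1/t]]$.

Thus $\Lambda$ is given by the polynomials $\Lambda(X^iU^j)$, $i+j<2k$, subject to finitely many linear relations and to $\deg\Lambda(X'^iY'^j)\le s$ for $i+j<2k$. These polynomials have degree at most $2kdn+s$, because $t^{-dn}X$ and $t^{-dn}U$ lie in $\cP_-$. In terms of their coefficient vector $v$, condition (\ref{lambda}) is a system $\mathsf{M}(\al,x)v=0$. The matrix $\mathsf{M}$ has at most $Cn$ rows and columns, and its entries are polynomials of degree at most $C$ in the coordinates of $(\al,x)$.

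Having a nonzero solution is a closed condition. The set where it holds is the projection of the variety defined by the equations of $\cW$ together with $\mathsf{M}v=0$ and $v\cdot v'=1$. This variety has degree at most $C^n$.
\end{proof}

Call $x$ \emph{reduced} if $x_i\ne\zeta x_j$ for all $i,j$ and all $\zeta\in\mu_d\setminus\{1\}$. The case $i=j$ says that $x_i\neq0$. The group $\mu_d^k$ acts on $\cW$ and preserves $\kappa$ and $\cD$. Every $x$ with nonzero entries has a reduced translate. Define the exceptional set
$$E=\{(\al,x)\in\cW:\ \text{no $\mu_d^k$-translate of $(\al,x)$ is both reduced and regular}\}.$$
By Lemma \ref{dual} it is closed and has degree at most $C^n$. It is defined over $\fq$, and is stable under scaling $\al$ or $x$.

\begin{lem}\label{smooth}
For every $\al$ we have $\dim(\cD_\al\setminus E_\al)\le n+(k-1)s$.
\end{lem}

\begin{proof}
It suffices to show that the $(k-1)m$ equations of $\cW_\al$ have independent differentials at a regular point with distinct $x_i$. A dependence gives polynomials $\lambda_i$ of degree less than $m$, not all zero, with $\sum_i\lambda_i=0$ and $\deg\{d\al x_i^{d-1}\lambda_i\}<-n$. Then
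$$\Lambda(f)=\sum_i\left(\lambda_i\frac{\partial f}{\partial X}(P_i)-[d\al x_i^{d-1}\lambda_i]\frac{\partial f}{\partial U}(P_i)\right)$$
is nonzero and satisfies (\ref{lambda}), a contradiction.
\end{proof}

\subsection{The lifting lemma}

\begin{lem}\label{lift}
Let $(S,\gm)$ be a complete Noetherian local $\kk$-algebra with residue field $\kk$, and let $\gs\subset\gm$ be an ideal. Let $(\al,x)\in\cW(S)$ have regular reduction modulo $\gm$, and let $\tilde\al\in A(S)$ satisfy $\tilde\al\equiv\al\pmod\gs$. Then there is $\tilde x\in V^k(S)$ with $\tilde x\equiv x\pmod\gs$ such that
\begin{itemize}
\item[(i)] $\kappa(\tilde\al,\tilde x)=\kappa(\al,x)$, and in particular $(\tilde\al,\tilde x)\in\cW(S)$;
\item[(ii)] the coefficients of $\tilde x_i-\tilde x_j$ lie in the ideal generated by those of $x_i-x_j$.
\end{itemize}
\end{lem}

\begin{proof}
Define $L,\cP,\cP_\pm,P_i,J$ over $S$ as above, completing all rings $\gm$-adically. Differentials are taken relative to $L$.

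An \emph{exact map} is an automorphism $\Psi$ of the plane over $L$, together with a primitive $f\in\cP$ of $\Psi^*(U\dd X)-U\dd X$. Exact maps form a group, the primitive of $\Psi_1\Psi_2$ being $f_1\circ\Psi_2+f_2$. If $\Psi=(X+\xi,U+\eta)$, we call $G=f-U\xi$ its \emph{potential}. It satisfies
\begin{equation}\label{pot}
\dd G=\eta\,\dd(X+\xi)-\xi\,\dd U.
\end{equation}
We need three facts. In (b) and (c), $\ga\subset\gm$ is an ideal and $H\in\ga\cP$.

(a) If $\Psi$ is the identity modulo $\g m$ and $G$ lies in the closure of $J$, then $\Psi$ fixes every $P_i$. Indeed, $\dd G$ vanishes at $P_i$, and $\dd(X+\xi),\dd U$ form a basis of the differentials.

(b) The equations $\xi=-H_U(X+\xi,U)$, $\eta=H_X(X+\xi,U)$ can be solved by iteration. By (\ref{pot}) they define an exact map $\Psi_H$ with potential $H(X+\xi,U)$. The map is the identity modulo $\ga$, and the potential is congruent to $H$ mod $\ga\gm$.

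(c) If $g_1,g_2$ are exact and $g_1g_2$ is the identity modulo $\gm$, then the potentials of $g_1\Psi_Hg_2$ and $g_1g_2$ differ by $H\circ g_2$ modulo $\ga\gm$. To see this, let $\omega=U\dd X$, let $v$ be the vector field $(\xi,\eta)$ of $\Psi_H$, and work modulo $\ga\gm$. If $f_1$ is the primitive of $g_1$, the two primitives differ by
$$\left(v(f_1)+H+\omega(v)\right)\circ g_2=\left(H+(g_1^*\omega)(v)\right)\circ g_2=H\circ g_2+\omega(g_{1*}v).$$
The last term is $U$ times the change in the first component of the map, so it cancels in the potential.

Now let $g$ be the shear $(X,U)\mapsto(X,Y)$, which is exact with primitive $\al X^{d+1}/(d+1)-wX$. Let $\tilde g$ be the same shear with $\tilde\al,\tilde w$ in place of $\al,w$. We shall choose $\tilde w\in L$ and exact maps $\Psi_\pm$ so that
$$\Theta=g^{-1}\Psi_-\tilde g\,\Psi_+$$
fixes every $P_i$. Begin with $\tilde w=w$ and $\Psi_\pm=\mathrm{id}$. The potential of $\Theta$ then lies in $\gs\cP$.

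Suppose that the potential lies in $J+\ga\cP$, where $\ga=\gs\gm^j$. By (\ref{reg}) for the reduction, it is congruent modulo $J+\ga\gm\cP$ to
$$H_++H_-+\theta_0+\theta_1X,\qquad H_+\in\ga\cP_+,\quad H_-\in\ga\,t^{-s-2}\cP_-,\quad\theta_0,\theta_1\in\ga L.$$
Replace $\Psi_+$, $\Psi_-$ and $\tilde g$ by
$$\Psi_+\Psi_{-H_+},\qquad\Psi_{-H_-\circ g^{-1}}\Psi_-,\qquad\Psi_{-\theta_0-\theta_1X}\,\tilde g.$$
The last replacement adds $\theta_1$ to $\tilde w$ and changes the primitive by a constant. By (c), the new potential lies in $J+\ga\gm\cP$. The process converges, and by (a) the limit $\Theta$ fixes every $P_i$.

The map $\Psi_+$ is given by elements of $\cP_+$. The map $\Psi_-$ acts on the plane with coordinates $X,Y$. Since $\dd X'\wedge\dd Y'=t^{2-s}\dd X\wedge\dd Y$, a function in $t^{-s-2}\cP_-$ produces a map which changes $X'$ and $Y'$ by elements of $t^{-2s}\cP_-$. So $\Psi_-$ and its inverse have this form too.

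Put $(\tilde x_i,\tilde u_i)=\Psi_+(P_i)$ and $\tilde y_i=\tilde u_i+\tilde\al\tilde x_i^d-\tilde w$. Then $\tilde x_i$ and $\tilde u_i$ contain no negative powers of $t$. On the other hand $(\tilde x_i,\tilde y_i)=\Psi_-^{-1}(x_i,y_i)$, so
$$\deg\tilde x_i<n,\qquad\deg(\tilde y_i-y_i)<-m-2s=-n-s.$$
As $\{\tilde\al(\tilde x_i^d-\tilde x_1^d)\}=\tilde y_i-\tilde y_1$, this proves (i). Modulo the coefficients of $x_i-x_j$ we have $P_i=P_j$, and hence $\tilde x_i=\tilde x_j$. This is (ii).
\end{proof}

\subsection{Local acyclicity}

Let $\overline{V^k}$ be the projective completion of $V^k$, with homogeneous coordinates $(x:z)$. Let $\cF$ be the extension by zero of $\Ql$ from $\cD$ to $A\times\overline{V^k}$.

\begin{prop}\label{acyclic}
The sheaf $\cF$ is universally locally acyclic over $A$ at every point $(\al,(x:z))$ with $(\al,x)\notin E$.
\end{prop}

\begin{proof}
The claim can be checked on the affine cone minus its vertex, and at closed points. There $\cF$ is extended by zero from the subset of $\cW\times\A^1$ on which $z\ne0$, $\kappa=z^d\kappa_0$, and the $x_i^d$ are nonzero and distinct. After a translation by $\mu_d^k$ we may work near a reduced regular point $(\al_0,x_0)\in\cW$. Near this point the condition on the $x_i^d$ just says that $x$ avoids the diagonals $x_i=x_j$. It is enough to show that $\cW$ is \'etale locally isomorphic over $A$ to $A\times\cW_{\al_0}$, compatibly with $\kappa$ and the diagonals.

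Let $S_1$ and $S_0$ be the completed local rings of $\cW$ and of $A\times\cW_{\al_0}$. In both, let $\gs$ be the ideal generated by the coordinates of $\al-\al_0$. Apply Lemma \ref{lift} in $S_0$ to move from $\al_0$ to $\al$, and in $S_1$ to move from $\al$ to $\al_0$. We obtain homomorphisms $f:S_1\to S_0$ and $f':S_0\to S_1$ over $A$. They are the identity modulo $\gs$, preserve $\kappa$, and map the ideal of each diagonal into the corresponding ideal.

Both composites are surjective endomorphisms of Noetherian rings, hence automorphisms. An automorphism of a Noetherian ring which maps an ideal into itself maps it onto itself. So $f$ is an isomorphism matching the diagonals.

Conditions (i) and (ii) of Lemma \ref{lift} are polynomial equations in $\tilde x$ and finitely many auxiliary unknowns. By Artin approximation \cite{artin} they have a solution on an \'etale neighbourhood in $A\times\cW_{\al_0}$ that agrees with $f$ modulo $\gm^2$. The induced map $S_1\to S_0$ is surjective. Comparing it with $f$ and using the same two remarks, we see that it too is an isomorphism matching the diagonals.
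\end{proof}

\section{The exceptional set for rational $\al$}\label{rational}

In this section we prove the following.

\begin{prop}\label{small}
Let $\al=a/r$, where $a\in\kk[t]$ is nonzero and $\deg a<b$. Then $\dim E_\al\le n-3b$.
\end{prop}

Let $Z$ be the set of the $n+e$ roots of $r$, and let $Z'\subset Z$ be the subset where $a\neq0$. A polynomial in $V$ is determined by its values on $Z'$. Let $F:V\to\A^m$ send $x$ to the first $m$ digits of $\al x^d$, so that $\cW_\al$ is the $k$-fold fibre product of $F$. If $F(x)=F(x')$, then $h(x,x')=r\{\al(x'^d-x^d)\}$ is a polynomial, and
\begin{equation}\label{hdef}
\deg h(x,x')<e+s,\qquad a(x'^d-x^d)=h(x,x')\ \text{ on }Z.
\end{equation}
We will use the fact that a polynomial $x$ of degree less than $n-j$ satisfies the $e+j$ linear conditions
\begin{equation}\label{forms}
\sum_{\rho\in Z}\frac{\xi(\rho)x(\rho)}{r'(\rho)}=0\qquad(\deg\xi<e+j).
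\end{equation}

\subsection{Dimension counts}

\begin{lem}\label{section}
Let $l\le2k$ and $e_0=5k^2e$, and work over an algebraically closed field. For $\rho\in Z$ let $C_\rho\subset\A^l$ be closed. Assume that, with at most $e_0$ exceptions, $C_\rho$ is a smooth irreducible curve on which the differentials of the coordinates are linearly independent over the constants. Let $\Xi$ be a space of linear forms $(\xi_\rho)_\rho$ on $\prod_\rho\A^l$, with $\dim\Xi\le e_0$, such that each nonzero member has at most $e_0$ zero components. Then
$$\dim\Big(\ker\Xi\cap\prod_\rho C_\rho\Big)\le\max\Big(\sum_\rho\dim C_\rho-\dim\Xi,\ \frac n4\Big).$$
\end{lem}

\begin{proof}
Let $(z_\rho)$ be the generic point of a component. Call $\rho$ free if it is not one of the exceptions and $z_\rho$ is transcendental.

Suppose that no nonzero $\xi\in\Xi$, defined over any extension field, kills the tangent line of $C_\rho$ at $z_\rho$ for all free $\rho$. Once the other coordinates are fixed, $\Xi$ then gives equations with independent differentials on a smooth variety. This yields the first bound.

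If there is such a $\xi$, adjoin its coordinates to the base field. Each free $z_\rho$ with $\xi_\rho\ne0$ is a zero of a nonzero differential, so it becomes algebraic. At most $2e_0$ of the $z_\rho$ can remain transcendental. The dimension is then at most $e_0+2le_0\le n/4$.
\end{proof}

We will apply the lemma over a field obtained by adjoining fewer than $n/4$ parameters. The second term in the maximum will therefore never matter.

\begin{lem}\label{transfer}
Let $T\subset V$ be constructible with $\dim T\le n-c+b+s$. The points of $\cW_\al$ with some $x_i\in T$ form a set of dimension at most $n-3b$.
\end{lem}

\begin{proof}
We first show that the $2k$-fold fibre product of $F$ has dimension at most $n+2k(b+s)$. Take a point of it and put $h_i=h(x_1,x_i)$. If $h_i=h_j$ with $i<j$, then by (\ref{hdef}) $x_j$ is algebraic over $x_i$, and we discard it. This leaves $l\le2k$ polynomials with distinct $h_i$.

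Adjoin the coefficients of the $h_i$, and apply Lemma \ref{section} to the sets
\begin{equation}\label{crho}
C_\rho:\quad a(\rho)(z_i^d-z_1^d)=h_i(\rho)\qquad(2\le i\le l)
\end{equation}
and the forms (\ref{forms}) for each $x_i$. For $\rho\in Z'$ the set $C_\rho$ has dimension $1$, and it is a curve of the form (\ref{curve}) when the $h_i(\rho)$ are distinct. So the transcendence degree is at most
$$(l-1)(e+s)+(n+e+lb)-le\le n+2k(b+s).$$

Now let $\delta_j$ be the dimension of the set of points of $F(T)$ whose fibre under $F$ has dimension $j$. Then $\delta_j\le\dim T$ and $\delta_j+2kj\le n+2k(b+s)$. Averaging these two inequalities,
$$\delta_j+kj\le n-c/2+(k+1)(b+s)\le n-3b.\qedhere$$
\end{proof}

Let $x\ne x'$ satisfy $F(x)=F(x')$, and put $u=-[\al(x'^d-x^d)]$ and $y=\{\al(x'^d-x^d)\}$. The orders of contact of the two corresponding sections, at $\tau\in\Omega$ and at $\infty$, are
\begin{align*}
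i_\tau&=\min\left(\ord_\tau(x'-x),\ \ord_\tau u\right),\\
i_\infty&=\min\left(n-1-\deg(x'-x),\ -m-1-\deg y\right).
\end{align*}
We denote the sum of all of them by $I(x,x')$.

\begin{lem}\label{four}
Each of the following conditions on $x\in V$ defines a set of dimension at most $n-c+b+s$.
\begin{itemize}
\item[(i)] $x$ vanishes at $c$ or more points of $Z$.
\item[(ii)] There is $x'\in V$ with $F(x')=F(x)$, $x'^d\ne x^d$ and $h(x,x')=0$.
\item[(iii)] There is a polynomial $\lambda\ne0$ with $\deg\lambda<n-c$ and $\deg\{\al x^{d-1}\lambda\}<-m-c$.
\item[(iv)] There is $x'\in V$ with $F(x')=F(x)$, $h(x,x')\neq0$ and $I(x,x')\ge c$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) is clear.

(ii) On $Z'$ we have $x'=\zeta x$ for one of the finitely many functions $\zeta:Z'\to\mu_d$. Let $r_1=\prod_{\rho\in Z'}(t-\rho)$ and $e_1=\#Z'-n\ge c$. Then $x$ is killed by the forms
$$v\mapsto\sum_{\rho\in Z'}\frac{\xi(\rho)\zeta(\rho)v(\rho)}{r_1'(\rho)}\qquad(\deg\xi<e_1).$$
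It suffices to show that they are independent on $V$. If the form given by some $\xi\neq0$ vanishes on $V$, then $\xi\zeta$ agrees on $Z'$ with a polynomial $\mu$ of degree less than $e_1$. Since $de<n$, this forces $\mu^d=\xi^d$, so $\mu=\zeta_0\xi$ with $\zeta_0\in\mu_d$. Then $\zeta=\zeta_0$ at more than $n$ points, and $x'=\zeta_0x$. This is a contradiction.

(iii) On $Z$ we have $ax^{d-1}\lambda=\mu$ for a polynomial $\mu$ of degree less than $e+s-c$. If $\mu=0$, then $x$ satisfies (i). Otherwise adjoin the coefficients of $\mu$ and apply Lemma \ref{section} to the sets $a(\rho)z_1^{d-1}z_2=\mu(\rho)$ and the forms (\ref{forms}) for $x$ and $\lambda$. These sets have dimension $1$ for $\rho\in Z'$. If also $\mu(\rho)\ne0$, then $\dd z_2/\dd z_1$ is nonconstant, because $p\nmid d-1$. We obtain the bound
$$(e+s-c)+(n+e+b)-(2e+c)=n-2c+b+s.$$

(iv) Let $h=h(x,x')$. Write $I(x,x')=I_0+I_1$, where $I_0$ is the contribution of $Z\cup\{\infty\}$. Since $h=ry=ru+a(x'^d-x^d)$, we have $\ord_\tau h\ge i_\tau$ and $\deg h<e+s-i_\infty$. So $h$ lies in one of finitely many spaces of dimension $e+s-I_0$.

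Adjoin the coefficients of $h$. The polynomial $\varpi=\prod_{\tau\notin Z}(t-\tau)^{i_\tau}$ divides $h$, so it becomes algebraic. Apply Lemma \ref{section} to (\ref{crho}) with $l=2$, using the forms (\ref{forms}) for $x$ and for $(x'-x)/\varpi$. The latter polynomial has degree less than $n-I_1$. We obtain the bound
$$(e+s-I_0)+(n+e+b)-(2e+I_1)\le n-c+b+s.\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{small}}

Suppose that $x\in E_\al(\Omega)$ has transcendence degree greater than $n-3b$. By Lemmas \ref{transfer} and \ref{four}, no entry of $x$ or of a $\mu_d^k$-translate of $x$ satisfies any of (i)--(iv). In particular the $x_i$ are nonzero, and we may assume that $x$ is reduced. Then $(\al,x)$ is not regular, and we have a nonzero $\Lambda$ as in (\ref{lambda}).

Number the entries so that $x_1,\dots,x_l$ are the distinct ones. The polynomials $h_i=h(x_1,x_i)$, $i\le l$, are distinct since (ii) fails. Consider the function
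$$H=rY=rU+a(X^d-x_1^d)\in\cP_+\cap t^{e+s-1}\cP_-.$$
It has the value $h_i$ at $P_i$, so $\prod_{i=1}^k(H-h_i)^2\in J$. The values of $\Lambda$ on polynomials in $H$ are thus determined by the $\Lambda(H^\nu)$ with $\nu<2k$. These are polynomials in $t$ of degree less than $2k(e+s)$. There are two cases.

\medskip
\emph{Case 1: some $\Lambda(H^\nu)$ is nonzero.} Let $\Omega_0$ be the field generated over $\kk$ by the coefficients of the $h_i$ and of the $\Lambda(H^\nu)$, $\nu<2k$. Its transcendence degree is at most $5k^2(e+s)$. For all but at most $4k^2(e+s)$ points $\rho\in Z$ the following hold: $a(\rho)\ne0$, every $x_i(\rho)$ is nonzero, the $h_i(\rho)$ with $i\le l$ are distinct, and some $\Lambda(H^\nu)(\rho)$ is nonzero.

Take such a $\rho$ and set $t=\rho$. Then $\Lambda$ becomes a linear form on a product of local rings, one at each of the distinct points $P_1(\rho),\dots,P_l(\rho)$. In each of them the $2k$-th power of the maximal ideal vanishes. The idempotents of the product are polynomials in $H$ over $\Omega_0$. Since $r(\rho)=0$, in the $i$-th local ring
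$$X=\sum_{\nu<2k}\binom{1/d}{\nu}x_i(\rho)^{1-d\nu}\left(\frac{H-h_i(\rho)}{a(\rho)}\right)^\nu.$$
The binomial coefficients are nonzero because $p>2dk$. So $\Lambda(X)=0$ gives a relation
$$\sum_{i\le l}\sum_{\nu<2k}c_{i,\nu}\,x_i(\rho)^{1-d\nu}=0,\qquad c_{i,\nu}\in\Omega_0.$$
The relation is nontrivial, since otherwise $\Lambda$ would vanish at $\rho$ on all polynomials in $H$.

The point $(x_1(\rho),\dots,x_l(\rho))$ lies on the irreducible curve (\ref{crho}). By the independence of the functions (\ref{indep}), it is algebraic over $\Omega_0$. Each remaining $\rho$ adds at most $k$ to the transcendence degree of $x$. The total is at most $9k^3(e+s)<n/2$, a contradiction.

\medskip
\emph{Case 2: $\Lambda$ kills every polynomial in $H$.} By the Chinese remainder theorem, $\Lambda=\Lambda_1+\dots+\Lambda_l$ with $\Lambda_i(I_i^{2k})=0$. The idempotents are again polynomials in $H$, so each $\Lambda_i$ kills all polynomials in $H$. Choose $i$ with $\Lambda_i\ne0$, and let $\nu$ be the largest integer with $\Lambda_i(I_i^\nu)\ne0$. Then $1\le\nu<2k$. We obtain a nonzero linear form $\sigma$ on $\Sym^\nu(I_i/I_i^2)$ with $\sigma((\dd H)^\nu)=0$. We will show that it cannot exist, by comparing degrees of bundles on $\PP^1$.

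Let $\cC$ be the conormal bundle of the section $P_i$. It has basis $\dd X,\dd U$ over $\Omega[t]$ and basis $\dd X',\dd Y'$ at $\infty$, so $\deg\cC=2-s$. A section of $\cC^\vee(-c)$ is a pair of polynomials $(\lambda,\lambda')$ with $\deg\lambda<n-c$ and $\deg(\lambda'+d\al x_i^{d-1}\lambda)<-m-c$. Since (iii) fails, it must be zero. Hence both line summands of $\cC$ have degree greater than $-c$.

Next, $\dd H=r\,\dd U+dax_i^{d-1}\dd X$ is a section of $\cC(e+s-1)$ that does not vanish at $\infty$. Its zeros are the common roots of $r$ and $ax_i$, and they are simple. Since (i) fails there are fewer than $b+c$ of them. The line subbundle $\cL\subset\cC$ spanned by $\dd H$ therefore satisfies $\deg(\cC/\cL)\ge e-2c$. As $p>\nu$, differentiation gives an isomorphism
$$(\Sym^\nu\cC)/\cL^\nu\cong\Sym^{\nu-1}\cC\otimes(\cC/\cL).$$
Every line summand of this bundle has degree at least $e-2kc$, and $\sigma$ is a nonzero linear form on its generic fibre.

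It remains to bound the poles of $\sigma$. Fix $\tau\in\Omega$. For each $j\le l$, $j\ne i$, choose $f_j\in\{X-x_j,U-u_j\}$ such that $\ord_\tau f_j(P_i)$ is the order of contact of $P_i$ and $P_j$ at $\tau$. For $g_1,\dots,g_\nu\in\{X-x_i,U-u_i\}$ we have
$$\sigma(\dd g_1\cdots\dd g_\nu)\prod_{j\ne i}f_j(P_i)^{2k}=\Lambda\Big(g_1\cdots g_\nu\prod_{j\neq i}f_j^{2k}\Big)\in\Omega[t].$$
The same computation with $X',Y'$ applies at $\infty$, where the right side has degree at most $s$. So $\sigma$ is a nonzero morphism to a line bundle of degree
$$s+2k\sum_{j\ne i}I(x_i,x_j)\le s+2k^2c,$$
where we used that (iv) fails. It follows that $e-2kc\le s+2k^2c$. This contradicts $e\ge6k^2c$, and the proposition is proved. \qed

\section{Proof of the main results}\label{main}

\subsection{Proof of Theorem \ref{thm1}}

We may assume that $\phi$ is as in section \ref{varieties}. Let
$$B=\{0\}\cup\{\al\in A:\ \dim E_\al>n-2b\}.$$
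As $E$ is closed and conic in both variables, $B$ is a closed cone. It is defined over $\fq$.

\begin{lem}\label{badalpha}
The set $B$ has codimension at least $b$ in $A$, and $\#B(\fq)\le C^nq^{M-b}$.
\end{lem}

\begin{proof}
The series $a/r$ with $\deg a<b$ form a $b$-dimensional subspace $A_0\subset A$. By Proposition \ref{small}, the union of the $E_\al$ over nonzero $\al\in A_0$ is a closed cone of dimension at most $n-2b-1$. Choose a linear subspace $\Pi\subset V^k$ of codimension $n-2b$ which meets this cone only at $0$.

Let $B'$ be the set of $\al$ for which $E_\al\cap\Pi$ contains a nonzero point. It is a closed cone, by the properness of $\PP(\Pi)$. It is the closure of the image of those components of $E\cap(A\times\Pi)$ that do not lie in $A\times\{0\}$, so its degree is at most $C^n$. It has no nonzero point in $A_0$, so its codimension is at least $b$. Finally $B\subset B'\cup\{0\}$.
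\end{proof}

Let $A^\circ=A\setminus B$, and let $\pi:A^\circ\times\overline{V^k}\to A^\circ$ be the projection. The stalk of $R^i\pi_*\cF$ at $\al$ is $H^i_c(\cD_\al,\Ql)$. By Lemma \ref{smooth} and Proposition \ref{acyclic}, we may apply Lemma \ref{lisse} with $D=n+(k-1)s$ and $D'=n-2b$. Hence $R^i\pi_*\cF$ is lisse for
$$i\ge i_0=2n-2b+(k-1)s+2.$$

\begin{lem}\label{constant}
For $i\ge i_0$ the sheaf $\cG=R^i\pi_*\cF$ is geometrically constant.
\end{lem}

\begin{proof}
Let $\psi:A\to A$ raise each coordinate to the $d$-th power, and put $A'=\psi^{-1}(A^\circ)$. The pullback of $\cD$ to $A'$ is stable under $(\beta,x)\mapsto(\theta\beta,\theta^{-1}x)$ for nonzero scalars $\theta$. So this family, and with it $\psi^*\cG$, descends to the image of $A'$ in $\PP^{M-1}$. By Lemma \ref{badalpha} and purity that image is simply connected. Thus $\psi^*\cG$ is constant, and the geometric monodromy group of $\cG$ is a quotient of $\mu_d^M$. Its order is prime to $p$, so it is trivial by purity on $A$.
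\end{proof}

It follows that for $i\ge i_0$ the trace of Frobenius on $H^i_c(\cD_\al,\Ql)$ is the same for all $\al\in A^\circ(\fq)$. By Proposition \ref{small}, one of these $\al$ is $1/r$.

We now bound the remaining degrees. The variety $\cD_\al$ is defined by $(k-1)(n+s)$ equations of degree $d$ in $kn$ variables, with a bounded number of linear subspaces removed. By Katz's bound, excision and the Mayer--Vietoris sequence, the sum of its Betti numbers is $O(C^n)$. The trace formula and Deligne's theorem give
$$\#\cD_\al(\fq)=\#\cD_{1/r}(\fq)+O\left(C^nq^{n-b}\right)\qquad(\al\in A^\circ(\fq)).$$
With (\ref{count}) and Proposition \ref{special} this becomes
$$R_k(\phi;\al,n)=q^{-(k-1)s}+O\left(C^nq^{-b}\right).$$
By Lemma \ref{badalpha}, the excluded $\al\in\T$ have measure at most $C^nq^{-b}$.

Finally, $b\ge2\delta n$ for some $\delta>0$ depending only on $d$ and $k$. Taking $q_0=C^{1/\delta}$ proves the theorem. \qed

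\subsection{Proof of Theorems \ref{thm2} and \ref{thm3}}

The measures of the exceptional sets in Theorem \ref{thm1} are summable over $n$, and there are only countably many boxes. Theorem \ref{thm2} follows from the Borel--Cantelli lemma.

For Theorem \ref{thm3}, fix $k$ and take $p$ so large that Theorem \ref{thm2} holds for all orders up to $k$. Write $Z=Z_{\al,n}$. Each nonzero $d$-th power in $\fq[t]$ has exactly $1/\lambda$ roots. So for $j\ge2$ the $j$-th factorial moment of $Z$ equals $\lambda^jR_j(\mathbf{1}_{\T^{j-1}};\al,n)$, while the mean of $Z$ is $\lambda(1-q^{-n})$. For almost every $\al$, the first $k$ factorial moments therefore tend to those of the Poisson law with mean $\lambda$.

For $j\le k$ the Bonferroni inequalities, applied to both laws, now give
$$\limsup_{n\to\infty}\left|\Pr(Z=j)-\frac{\lambda^j}{j!}\exp(-\lambda)\right|\le\frac{2}{j!\,(k-j)!}.$$
Each of the two laws gives mass at most $1/k!+o(1)$ to the integers above $k$. The upper limit in Theorem \ref{thm3} is thus at most $(2^{k+1}+2)/k!$, which is less than $\varepsilon$ for large $k$. \qed

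\end{document}
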